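\documentclass[12pt]{amsart}
\usepackage{amsthm, amssymb, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\Ab}{\mathrm{Ab}}

\title[The rank of Morava $K$-theory]{Commuting Tuples and the Rank of the\\ Morava $K$-theory of a Finite Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d_n(G)$ be the rank of the Morava $K$-theory $K(n)^*(BG)$ of a finite group $G$ at a prime $p$. A conjecture of Hopkins, Kuhn and Ravenel, disproved by Kriz, said that $d_n(G)$ is the number of conjugacy classes of commuting $n$-tuples of $p$-elements. We prove that this becomes true, for all $G$, $p$ and $n$, when each class is counted with a weight attached to its centralizer. Beyond an explicit bound the weights do not depend on $n$. Consequently $\sum_n d_n(G)t^n$ is a rational function, $d_n(G)$ is eventually a polynomial in $p^n$, and evenness at one explicit height implies evenness at all heights.
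\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Fix a prime $p$ and a finite group $G$. For $k\geq 0$, let $G^{(k)}$ be the set of $k$-tuples of pairwise commuting elements of $p$-power order. The group $G$ acts on it by simultaneous conjugation, and we write $c_k(G)$ for the number of orbits. Let $Z_G(\bg)$ be the centralizer of a tuple $\bg$, and let $z(G)$ be the number of central $p$-elements of $G$.

\begin{defn}
The \textbf{types} of $G$ are the subgroups $Z_G(\bg)$, for $\bg\in G^{(k)}$ and $k\geq0$. If $w$ is a $\Q$-valued isomorphism invariant of finite groups, the \textbf{weighted class number} is
$$c_k^w(G)=\sum_{[\bg]\in G^{(k)}/G}w(Z_G(\bg)).$$
\end{defn}

Sharma \cite{Sh} counts classes of commuting tuples in a finite algebra by fixing the first entry and passing to its centralizer. His argument works for groups, and it allows weights.

\begin{theorem}\label{Tbranch}
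For every $w$ and every $k\geq 0$,
\begin{equation}\label{Ebranch}
c^w_{k+1}(G)=\sum_{[g]\in G^{(1)}/G}c^w_k(Z_G(g)).
\end{equation}
The series $h_G(t)=\sum_{k\geq0}c_k^w(G)t^k$ is a $\Q$-linear combination of the functions $1/(1-z(Z)t)$, where $Z$ runs over the types of $G$.
\end{theorem}
\begin{proof}
Classes of $(k+1)$-tuples whose first entry is conjugate to $g$ correspond to classes of $k$-tuples in $Z_G(g)$, with the same centralizers. This gives (\ref{Ebranch}). Separating the central elements, we get
$$(1-z(G)t)\,h_G(t)=w(G)+t\sum_{[g]\text{ non-central}}h_{Z_G(g)}(t).$$
For non-central $g$, each type $Z$ of $Z_G(g)$ is a type of $G$. Its centre contains both $g$ and the centre of $G$, so $z(Z)>z(G)$. Induction on $|G|$ and partial fractions finish the proof.
\end{proof}

\subsection{Morava $K$-theory of Finite Groups}
For $n\geq1$, let $K(n)$ be Morava $K$-theory at $p$, with coefficients the graded field $\F_p[v_n^{\pm1}]$. Let $d_n(G)$ be the rank of $K(n)^*(BG)$, and let $o_n(G)$ be the rank of its odd-degree part. Ravenel \cite{Ra} proved in 1982 that $d_n(G)$ is finite, which raised the problem of determining it. Kuhn \cite{Ku} did so for groups with abelian Sylow $p$-subgroups. Hopkins, Kuhn and Ravenel \cite[Theorem B]{HKR} computed the Euler characteristic for all $G$. Their result is
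\begin{equation}\label{EHKR}
d_n(G)=c_n(G)+2o_n(G).
\end{equation}
Call $G$ \textbf{good} if $o_n(G)=0$ for all $n$. (This is the usage of \cite{BS2}. The word has a stronger meaning in \cite{HKR}.) It was conjectured that every finite group is good, which would have solved the problem. But Kriz \cite{Kr} and Kriz and Lee \cite{KL} showed that, for odd $p$, the unitriangular group $U_4(\F_p)$ has $o_n>0$ for all $n\geq2$.

We correct the formula $d_n=c_n$ by inserting weights. In Section~\ref{S2} we shall see that there is a unique homomorphism $\mu_n\colon K_0(\mathrm{Var}_\C)\to\Z$, on the Grothendieck group of complex varieties, which sends a smooth projective variety $M$ to the rank of $K(n)^*(M)$.

\begin{defn}\label{Dweight}
Let $H$ be a finite group, and let $F$ be the variety of complete flags in a faithful $m$-dimensional complex representation of $H$. The \textbf{weight} of $H$ at height $n$ is
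$$w_n(H)=\frac{\mu_n(F/H)}{m!},$$
where $F/H$ is the quotient variety.
\end{defn}

The weight does not depend on the representation, and it does not depend on $n$ once $p^n>\binom m2$ (Lemma~\ref{Lweight}). We denote this stable value by $w_\infty(H)$. Our main result is the following.

\begin{theorem}\label{Tmain}
For every finite group $G$, every prime $p$ and every $n\geq1$,
$$d_n(G)=\sum_{[\bg]\in G^{(n)}/G}w_n(Z_G(\bg)).$$
\end{theorem}

Theorem~\ref{Tbranch} then describes how the rank varies with the height.

\begin{theorem}\label{Tcons}
Suppose that $G$ has a faithful complex representation of dimension $m$. Choose $n_0\geq1$ with $p^{n_0}>\binom m2$, and let $\rho$ be the $p$-rank of $G$.
\begin{enumerate}
\item The series $\sum_{n\geq1}d_n(G)t^n$ is a rational function. For $n\geq n_0$, both $d_n(G)$ and $o_n(G)$ are given by polynomials in $p^n$ with rational coefficients, and
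$$d_{n+1}(G)=\sum_{[g]\in G^{(1)}/G}d_n(Z_G(g)).$$
\item The following are equivalent:
\begin{enumerate}
\item $G$ is good;
\item $o_n(G)=0$ for some $n\geq n_0+\rho$;
\item $o_{n_0}(Z)=0$ for every type $Z$ of $G$;
\item $w_\infty(Z)=1$ for every type $Z$ of $G$.
\end{enumerate}
\item If $G$ is not good, then $o_n(G)\sim\kappa\, b^n$ as $n\to\infty$. Here $\kappa$ is a positive rational number, and $b$ is the largest order of an abelian $p$-subgroup whose centralizer is not good.
\item In all cases, $d_n(G)/c_n(G)=1+O(p^{-n})$.
\end{enumerate}
\end{theorem}

In Sections~\ref{S5} and~\ref{S6} we apply these theorems to matrix groups in their defining characteristic. Table~\ref{Tab1} shows the outcome. In particular, $GL_s(\F_p)$ is not good for odd $p$ and $s\geq63$, in contrast with the cross-characteristic groups studied in \cite{HMS}.

\begin{table}[h]
\def\arraystretch{1.5}
$$\begin{array}{ccc}\hline
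G & o_n(G) & \\ \hline
U_4(\F_p) & p^{n-4}\,o_4(G) & n\geq4\\
GL_s(\F_p),\ s\geq63 & \sim\kappa\,p^{jn} & \lfloor (s-63)^2/4\rfloor\leq j<\lfloor s^2/4\rfloor\\ \hline
\end{array}$$
\caption{The rank of the odd part, for odd $p$}\label{Tab1}
\end{table}

The earlier comparisons of heights that we know of carry evenness downwards. By Ravenel, Wilson and Yagita \cite{RWY}, a group is good if $o_n=0$ for infinitely many $n$. By Barthel and Stapleton \cite{BS1}, the types of a good group are good. Theorem~\ref{Tcons} carries evenness upwards, and it determines all the higher ranks from finitely many ranks at height $n_0$. We know of no earlier formula or polynomiality result for the rank that covers groups which are not good.

The geometric input is Bergh's destackification theorem \cite{Be}. It was applied to derived categories in \cite{BLS}. The closest precedent for our Theorem~\ref{Torb} is the work of Bergh, Gorchinskiy, Larsen and Lunts \cite{BGLL}, who compare the categorical measures of a quotient stack and of its extended quotient. Evaluating torsion-sensitive measures on classes attached to a finite group is an idea of Ekedahl \cite{Ek2}. The use of flags to make stabilizers abelian goes back to Quillen and is basic to \cite{HKR}. We leave two questions open:
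\begin{itemize}
\item Is there a purely group-theoretic expression for $w_\infty(H)$?
\item Does the rationality in Theorem~\ref{Tcons} extend to $EG\times_GY$, for every finite $G$-complex $Y$?
\end{itemize}

\subsection*{Notations}
The $p$-part of a positive integer $r$ is $r_p$, and $C_r$ is the group of $r$th roots of unity. Varieties are over $\C$ and may be reducible. An injective morphism identifies the class of its source in $K_0(\mathrm{Var}_\C)$ with that of its constructible image. The cohomology of a stack is that of its homotopy type \cite{No}, which for a quotient stack is the Borel construction. We write $K^*$ for $K(n)^*$, and $d_n(X)$ for the rank of $K^*(X)$. Chern classes and Thom classes act through the $MU$-module structure of $K(n)$, so the prime $2$ needs no special treatment. Recall that $K^*(BC_r)$ has the basis $x^j$, $0\leq j<r_p^n$, where $x$ is the first Chern class of a faithful character.

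\section{Weights of Types}\label{S2}
The height $n$ is fixed in this section and the next. By an \emph{orbifold} we mean a smooth proper Deligne--Mumford stack $X$ over $\C$ whose coarse space $\underline X$ is projective. The generic stabilizer need not be trivial.

\begin{defn}
An orbifold $X$ is \textbf{split} if it has line bundles $L_1,\dots,L_l$ such that the stabilizer of each point acts faithfully on the fibre of $L_1\oplus\dots\oplus L_l$.
\end{defn}

In that case $X=[Y/T]$, where $T=\Gm^l$ and $Y$ is the $T$-bundle associated with the $L_i$. Here $Y$ is a smooth separated algebraic space, so $Y(\C)$ is a complex manifold. All stabilizers are abelian. Smooth closed substacks of $X$, and projective bundles over $X$, are again split orbifolds.

\begin{defn}\label{Dmod}
Let $D\subset X$ be a connected smooth closed substack of codimension $\ell\geq1$. A \textbf{modification} $f\colon X'\to X$ with centre $D$ and multiplicity $e$ is one of the following:
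\begin{enumerate}
\item the blow-up of $D$, with $e=\ell$;
\item when $\ell=1$, the $r$th root stack along $D$, with $e=r_p^n$.
\end{enumerate}
\end{defn}

In both cases $f$ is an isomorphism over $X\setminus D$, and the reduced preimage $E$ of $D$ is a smooth divisor.

In the first case, $E$ is the projectivized normal bundle of $D$. The map $f$ is representable and projective, so $X'$ is a split orbifold if $X$ is.

In the second case, $\underline{X}'=\underline X$. The map $E\to D$ is the $C_r$-gerbe of $r$th roots of $\mathcal O(D)|_D$, and $C_r$ acts faithfully on $\mathcal O(E)|_E$. Adding $\mathcal O(E)$ to the list of line bundles shows again that $X'$ is split if $X$ is.

\begin{lemma}\label{Lmod}
Let $X'\to X$ be a modification of a split orbifold, and suppose that $d_n(D)$ is finite. Then
$$d_n(X')=d_n(X)+(e-1)\,d_n(D).$$
In particular, $d_n(X')$ is finite if and only if $d_n(X)$ is.
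\end{lemma}
\begin{proof}
Put $W=X\setminus D=X'\setminus E$, with coarse map $\pi\colon W\to\underline W$. By proper base change, both sides of
$$f^*\colon H^*(X,D;\F_p)\to H^*(X',E;\F_p)$$
are identified with $H^*_c(\underline W,R\pi_*\F_p)$. So $f^*$ is an isomorphism in mod $p$ cohomology, and hence in $K^*$. This gives a long exact sequence
\begin{equation}\label{EMV}
\cdots\to K^*(X)\to K^*(X')\oplus K^*(D)\to K^*(E)\to\cdots.
\end{equation}

Let $x=c_1(\mathcal O(E)|_E)$. The homotopy fibre of $E\to D$ is $\PP^{\ell-1}$ or $BC_r$. In either case $1,x,\dots,x^{e-1}$ restrict to a basis of its Morava $K$-theory. The Leray--Hirsch theorem gives
$$K^*(E)=\bigoplus_{j=0}^{e-1}x^jK^*(D).$$

The summand with $j=0$ is the image of $K^*(D)$. The Gysin map of the inclusion $i\colon E\to X'$ satisfies $i^*i_*(y)=xy$, so the other summands lie in the image of $K^*(X')$. Thus (\ref{EMV}) breaks into short exact sequences. Since $d_n(E)=e\,d_n(D)$, the formula follows.
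\end{proof}

By Bittner's theorem \cite{Bi}, the group $K_0(\mathrm{Var}_\C)$ is generated by smooth projective varieties, subject only to the relations $[\emptyset]=0$ and $[\mathrm{Bl}_DM]-[E]=[M]-[D]$ for smooth closed $D\subset M$. Lemma~\ref{Lmod} and the equality $d_n(E)=\ell\,d_n(D)$ show that $d_n$ respects these relations. This defines $\mu_n$.

\begin{lemma}\label{Lmu}
Let $S$ be a variety. Then $\mu_n(S\times\Gm)=0$. Moreover, $\mu_n(S)$ has the same value for all $n$ with $p^n>\dim S$.
\end{lemma}
\begin{proof}
By resolution of singularities, $[S]$ is an integer combination of smooth projective varieties of dimension at most $\dim S$. So we may assume that $S$ is smooth and projective. The first claim then follows from $d_n(S\times\PP^1)=2d_n(S)$.

The first possible differential in the Atiyah--Hirzebruch spectral sequence for $K(n)$ has length $2p^n-1$. If $p^n>\dim S$, this exceeds the real dimension of $S$. Hence $d_n(S)=\dim H^*(S;\F_p)$.
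\end{proof}

For a split orbifold $X$, let $\underline X_j\subset\underline X$ be the constructible set of points whose stabilizer has a Sylow $p$-subgroup of order $p^j$. For $k\geq0$ put
$$I_k(X)=\sum_{j\geq0}p^{jk}\mu_n(\underline X_j).$$
In particular $I_0(X)=\mu_n(\underline X)$. The same definition applies to locally closed substacks, and $I_k$ is additive over partitions.

\begin{lemma}\label{Lproj}
Let $X$ be a split orbifold.
\begin{enumerate}
\item $X$ has a finite partition into locally closed substacks of the form $S\times BA$, with $S$ a variety and $A$ a finite abelian group.
\item If $\mathcal V$ is a vector bundle of rank $\ell$ on $X$, then $I_k(\PP(\mathcal V))=\ell\,I_k(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $X=[Y/T]$. The stabilizers have bounded order, so only finitely many subgroups $A\subset T$ occur. The locus $Y_A$ with stabilizer $A$ is locally closed, and the torus $T/A$ acts freely on it. By Hilbert's Theorem 90, the quotient can be partitioned into varieties $S$ over which this torsor is trivial. The part of $X$ over $S$ is $S\times[(T/A)/T]=S\times BA$.

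(2) Refine the partition so that, on each piece, every $A$-isotypic component of $\mathcal V$ is trivial over $S$. The part of $\PP(\mathcal V)$ over $S\times BA$ is then $S\times[\PP^{\ell-1}/A]$, with $A$ acting diagonally.

Partition $\PP^{\ell-1}$ into the orbits $O$ of the diagonal torus. The stabilizer in $A$ is constant on $O$, and $O/A$ is a torus of the same dimension as $O$. By Lemma~\ref{Lmu}, the orbits of positive dimension contribute $0$ to $I_k$. Each of the $\ell$ fixed points contributes $I_k(S\times BA)$.
\end{proof}

\begin{lemma}\label{Lweight}
Let $V_1,\dots,V_l$ be representations of a finite group $H$, of dimensions $m_1,\dots,m_l$, whose direct sum is faithful. Let $F'$ be the product of their complete flag varieties. Then $[F'/H]$ is a split orbifold, and
$$\frac{\mu_n(F'/H)}{m_1!\cdots m_l!}$$
does not depend on the choice of the $V_i$. In particular $w_n(H)$ is well defined and equals this ratio. In the notation of Definition~\ref{Dweight}, it is independent of $n$ for $p^n>\binom m2$.
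\end{lemma}
\begin{proof}
Suppose that $h\in H$ fixes a point of $F'$ and acts trivially on the successive quotients of all its flags. Then $h$ is unipotent and of finite order, so $h=1$. Thus the tautological line bundles split $[F'/H]$.

Let $F''$ come from a second choice, with dimensions $m_i'$. The stack $[(F'\times F'')/H]$ is a tower of projective bundles over $[F'/H]$, and also over $[F''/H]$. Lemma~\ref{Lproj} with $k=0$ gives
$$\Big(\prod m_i'!\Big)\mu_n(F'/H)=\mu_n((F'\times F'')/H)=\Big(\prod m_i!\Big)\mu_n(F''/H).$$
The last claim follows from Lemma~\ref{Lmu}, since $\dim F=\binom m2$.
\end{proof}

\section{The Orbifold Case}\label{S3}
We shall use the following special case of \cite[Theorem 1.2]{Be}.

\begin{theorem}[Bergh]\label{TBergh}
Let $X$ be a smooth separated Deligne--Mumford stack of finite type over $\C$. Assume that its stabilizers are abelian, and trivial on a dense open substack. Then there is a sequence
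$$X_s\to\dots\to X_1\to X_0=X,$$
in which each map is a blow-up along a smooth closed substack of positive codimension or a root stack along a smooth divisor, with the following property. The coarse space $M$ of $X_s$ is smooth, and $X_s$ is an iterated root stack of $M$ along the components of a simple normal crossings divisor.
\end{theorem}

\begin{theorem}\label{Torb}
Every split orbifold $X$ satisfies $d_n(X)=I_n(X)$.
\end{theorem}
\begin{proof}
We use induction on $\dim X$, and we may assume that $X$ is connected. Write $X=[Y/T]$.

\medskip
\textbf{When the generic stabilizer is trivial:} First let $X''\to X'$ be any modification of split orbifolds of the same dimension as $X$, with centre $D$ and multiplicity $e$. Then $I_n(E)=e\,I_n(D)$. For a blow-up this is Lemma~\ref{Lproj}. For a root stack it holds because $E$ and $D$ have the same coarse space, and the orders of the stabilizers are multiplied by $r$. Additivity gives
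$$I_n(X'')=I_n(X')+(e-1)I_n(D).$$
By induction, $d_n(D)=I_n(D)$. Comparing with Lemma~\ref{Lmod}, we see that the theorem holds for $X''$ if and only if it holds for $X'$.

Now apply Theorem~\ref{TBergh}, taking the connected components of each centre one at a time. The map $X_s\to X$ is a composite of modifications. So is $X_s\to M$: by the normal crossings condition, each component of the divisor stays smooth when roots are taken along the others. The variety $M$ is smooth and projective, so $d_n(M)=\mu_n(M)=I_n(M)$. The theorem therefore holds for $X_s$, and then for $X$. (In dimension $0$, the stack $X$ is a point and no modification occurs.)

\medskip
\textbf{When the generic stabilizer $A\subset T$ is arbitrary:} As $Y$ is irreducible, $A$ acts trivially on it. Put $X'=[Y/(T/A)]$. This is a split orbifold of the same dimension, with trivial generic stabilizer and the same coarse space. Its stabilizers are those of $X$ modulo $A$, so $I_n(X)=|A|_p^n\,I_n(X')$.

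The homotopy fibre of $X\to X'$ is $BA$. In suitable coordinates on $T$ we have $A=\prod C_{r_i}$. Hence $K^*(BA)$ has a basis of $|A|_p^n$ monomials in Chern classes of characters of $T$, and these classes extend to $X$. The Leray--Hirsch theorem gives $d_n(X)=|A|_p^n\,d_n(X')$. The first case, applied to $X'$, completes the induction.
\end{proof}

\section{The Finite Group Case}\label{S4}
Let $V$ be a faithful $m$-dimensional representation of $G$, and let $F$ be its flag variety. The orbifold $[F/G]$ is split by Lemma~\ref{Lweight}, and it is a tower of projective bundles over $BG$. The Leray--Hirsch theorem and Theorem~\ref{Torb} give
\begin{equation}\label{Eflag}
m!\,d_n(G)=d_n([F/G])=I_n([F/G]).
\end{equation}

For example, let $p=2$ and let $G$ be the quaternion group acting on $\C^2$. The quotient $F/G=\PP^1$ has three points with stabilizer $C_4$, and all other points have stabilizer $C_2$. So $2d_n(G)=3\cdot4^n+(2-3)2^n$, which is the known value.

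\subsection{Calculating $d_n(G)$}
\begin{lemma}\label{Linertia}
We have $I_n([F/G])=\sum_{[\bg]\in G^{(n)}/G}\mu_n(F^{\bg}/Z_G(\bg))$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the variety of pairs $(x,\bg)\in F\times G^{(n)}$ such that $\bg$ fixes $x$. The right-hand side is $\mu_n(\Sigma/G)$.

The eigenvalues of the entries of $\bg$ on the successive quotients of the flag $x$ define a function $\Sigma\to(\C^\times)^{mn}$. It is locally constant and $G$-invariant. Let $\Sigma_\lambda$ be its level sets. An element of the stabilizer $G_x$ is determined by its eigenvalues on these quotients. Hence $\Sigma_\lambda\to F$ is injective, and so is $\Sigma_\lambda/G\to F/G$.

The group $G_x$ is abelian, so exactly $|G_x|_p^n$ tuples in $G^{(n)}$ fix $x$. The orbit of $x$ therefore lies in the image of $\Sigma_\lambda/G$ for exactly $|G_x|_p^n$ values of $\lambda$. Summing $\mu_n(\Sigma_\lambda/G)$ over $\lambda$ gives $I_n([F/G])$.
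\end{proof}

\begin{lemma}\label{Lfixed}
For $\bg\in G^{(n)}$ and $Z=Z_G(\bg)$, we have $\mu_n(F^{\bg}/Z)=m!\,w_n(Z)$.
\end{lemma}
\begin{proof}
Let $V_1,\dots,V_l$ be the common eigenspaces of $\bg$, of dimensions $m_1,\dots,m_l$. They are representations of $Z$ with faithful sum. A flag fixed by $\bg$ is given by a flag in each $V_i$, together with the order in which the eigenspaces contribute. So $F^{\bg}$ is, $Z$-equivariantly, a disjoint union of $m!/\prod m_i!$ copies of the product of the flag varieties of the $V_i$. Now apply Lemma~\ref{Lweight}.
\end{proof}

Equation~(\ref{Eflag}) and Lemmas~\ref{Linertia} and~\ref{Lfixed} prove Theorem~\ref{Tmain}.

\subsection{Branching Rules for the Rank}
We turn to Theorem~\ref{Tcons}. The representation $V$ is faithful on every subgroup $H$ of $G$, so the same $n_0$ serves for all of them. Theorem~\ref{Tmain} and equation~(\ref{EHKR}) give, for $n\geq n_0$,
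\begin{equation}\label{Estable}
d_n(H)=c_n^{w_\infty}(H),\qquad 2o_n(H)=c_n^{w_\infty-1}(H).
\end{equation}
Each $z(Z)$ is a power of $p$. Part (1) of Theorem~\ref{Tcons} now follows from Theorem~\ref{Tbranch}.

Iterating (\ref{Ebranch}) for the weight $w_\infty-1$, we also get
\begin{equation}\label{Eodd}
o_{n_0+k}(G)=\sum_{[\bg]\in G^{(k)}/G}o_{n_0}(Z_G(\bg)).
\end{equation}
All the terms in this sum are non-negative.

\begin{lemma}\label{Lgood}
Conditions (a)--(d) of Theorem~\ref{Tcons}(2) are equivalent.
\end{lemma}
\begin{proof}
Clearly (a) implies (b).

An abelian $p$-subgroup of $G$ is generated by $\rho$ elements. So every type occurs in (\ref{Eodd}), up to conjugacy, when $k\geq\rho$. Thus (b) implies (c).

Assume (c), and let $Z$ be a type. The types of $Z$ are types of $G$. By induction on $|Z|$, those other than $Z$ itself have $w_\infty=1$. Then (\ref{Estable}) reads $0=z(Z)^{n_0}(w_\infty(Z)-1)$, which proves (d).

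Finally, (d) and (\ref{Estable}) give $o_n(G)=0$ for all $n\geq n_0$. A finite group with $o_n=0$ for infinitely many $n$ is good (\cite{RWY}; see also \cite[Proposition 3.22]{BS2}). This proves (a).
\end{proof}

\subsection{Growth of the Odd Part}
\begin{lemma}\label{Lgrowth}
Suppose that $G$ is not good, and let $b$ be as in Theorem~\ref{Tcons}(3). Then $o_n(G)\sim\kappa b^n$ for some rational $\kappa>0$. If $a$ is the largest order of an abelian $p$-subgroup of $G$, then $b\leq a/p$.
\end{lemma}
\begin{proof}
Let $Z$ be a type and let $k\geq\rho$. A tuple with centralizer $Z$ consists of central $p$-elements of $Z$. Conversely, we may take one $\rho$-tuple with centralizer $Z$ and append any $k-\rho$ central $p$-elements of $Z$. So the number of classes in $G^{(k)}$ with centralizer conjugate to $Z$ lies between $z(Z)^{k-\rho}/|G|$ and $z(Z)^k$.

By Lemma~\ref{Lgood}, some type has $o_{n_0}(Z)>0$. Let $b'$ be the largest value of $z(Z)$ among such types. By (\ref{Eodd}), the ratio $o_n(G)/b'^{\,n}$ lies between two positive constants for large $n$. As $o_n(G)$ is a polynomial in $p^n$, this ratio tends to a positive rational number.

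We show that $b'=b$. Every type is the centralizer of the group of its central $p$-elements, so $b'\leq b$. Conversely, let $A$ be an abelian $p$-subgroup such that $Z_G(A)$ is not good. By Lemma~\ref{Lgood}, some type $Z$ of $Z_G(A)$ has $o_{n_0}(Z)>0$. The centre of $Z$ contains $A$, so $|A|\leq b'$.

Finally, let $A$ be an abelian $p$-subgroup of order $a$. It contains every $p$-element that centralizes it, so it is a Sylow $p$-subgroup of $Z_G(A)$. By the transfer, $K^*(BZ_G(A))$ embeds in $K^*(BA)$, which is even. Thus $Z_G(A)$ is good, and $b<a$.
\end{proof}

Since $c_n(G)\geq a^n/|G|$, Lemma~\ref{Lgrowth} gives parts (3) and (4). The proof of Theorem~\ref{Tcons} is complete.

\subsection{Comparison with the Class of $BH$}
The Grothendieck ring of stacks over $\C$ is obtained from $K_0(\mathrm{Var}_\C)$ by inverting the class $\mathbb L$ of the affine line and all $\mathbb L^i-1$ with $i\geq 1$ \cite{Ek1}. Write $\{X\}$ for the class of a stack $X$. In this ring $\{BA\}=1$ for finite abelian $A$, and the class of a projective bundle is the product of the classes of its base and fibre \cite{Ek1,Ek2}.

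\begin{lemma}\label{LEk}
If $\{BH\}=1$, then $w_\infty(H)=1$. Hence $G$ is good whenever $\{BZ\}=1$ for all its types $Z$.
\end{lemma}
\begin{proof}
Let $F$ be as in Definition~\ref{Dweight}. Lemma~\ref{Lproj}(1) gives $\{F/H\}=\{[F/H]\}$, and this equals $\{F\}\{BH\}=\{F\}$.

By Bittner's theorem, the mod $p$ Poincar\'e polynomial of smooth projective varieties defines a ring homomorphism $P\colon K_0(\mathrm{Var}_\C)\to\Z[u]$. It sends $\mathbb L$ to $u^2$, so it extends to stacks with values in $\Q(u)$. Therefore $P(F/H)=P(F)$. At $u=1$ this reads $m!\,w_\infty(H)=m!$, by the proof of Lemma~\ref{Lmu}. The second claim follows from Lemma~\ref{Lgood}.
\end{proof}

\section{The $4\times4$ Unitriangular Case}\label{S5}
In the rest of the paper $p$ is odd and $U=U_4(\F_p)$. Branching rules for small unitriangular groups were studied by Kaur, Sharma and Singh \cite{KSS}. We derive the ones we need.

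Two elements $1+(x_{ij})$ and $1+(y_{ij})$ of $U$ commute exactly when
\begin{equation}\label{Ecomm}
\begin{gathered}
x_{12}y_{23}=y_{12}x_{23},\qquad x_{23}y_{34}=y_{23}x_{34},\\
x_{12}y_{24}+x_{13}y_{34}=y_{12}x_{24}+y_{13}x_{34}.
\end{gathered}
\end{equation}
The subgroup $N=\{x_{12}=x_{34}=0\}$ is elementary abelian of order $p^4$. The subgroup $\{x_{23}=0\}$ is extraspecial of order $p^5$ and exponent $p$. We use the following labels:
\begin{itemize}
\item $M$ is any of the $p+1$ maximal subgroups containing $N$. Each is a semidirect product $N\rtimes C_p$.
\item $L$ is the product of $C_p$ with the extraspecial group of order $p^3$ and exponent $p$.
\item $\Ab_i$ is any abelian group of order $p^i$.
\end{itemize}

\begin{lemma}\label{LU}
The centralizer of $g=1+(y_{ij})\in U$, and the number of classes of each kind, are as follows.
\def\arraystretch{1.3}
$$\begin{array}{lcc}\hline
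\text{Condition on $g$} & \text{Type} & \text{Classes}\\ \hline
\text{central} & U & p\\
g\in N,\ y_{23}=0,\ \text{non-central} & M & p^2-1\\
g\notin N,\ y_{23}=0 & L & p^3-p\\
g\notin N,\ y_{23}\neq0 & \Ab_3 & (p-1)(p^2-1)\\
g\in N,\ y_{23}\neq0 & \Ab_4 & p^2-p\\ \hline
\end{array}$$
\end{lemma}
\begin{proof}
In the second row, (\ref{Ecomm}) reduces to one non-trivial linear condition on $(x_{12},x_{34})$. In the third row it forces $x_{23}=0$, so we get the centralizer of a non-central element in the extraspecial group of order $p^5$. In the fourth row it forces $(x_{12},x_{34})$ to be a multiple of $(y_{12},y_{34})$. The centralizer is then generated by $g$ and by $Z_N(g)$, which has order $p^2$. In the last row the centralizer is $N$. To count classes, divide the number of elements in each row by the index of the centralizer.
\end{proof}

By (\ref{Ecomm}), the centre of $M$ has order $p^2$. The other elements of $N$ have centralizer $N$ in $M$, and the elements of $M\setminus N$ have centralizer $\Ab_3$ in $M$. The centre of $L$ has order $p^2$, and its other elements have centralizer $\Ab_3$. In the order $U,M,L,\Ab_3,\Ab_4$, with one column for the branches of each type, the branching matrix is
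$$\mathcal B=\begin{pmatrix}
p&0&0&0&0\\
p^2-1&p^2&0&0&0\\
p^3-p&0&p^2&0&0\\
(p-1)(p^2-1)&p^3-p^2&p^3-p&p^3&0\\
p^2-p&p^3-p&0&0&p^4
\end{pmatrix}.$$
Summing the first column of $\mathcal B^n$ gives
$$c_n(U)=p^{4n-2}+(2p+1)p^{3n-1}-(p+1)^2p^{2n-2}+p^{n-1}.$$

\begin{theorem}
For $n\geq4$ we have $o_n(U)=p^{n-4}o_4(U)$, and hence
$$d_n(U)=c_n(U)+2p^{n-4}o_4(U).$$
Moreover, $\{BU\}\neq1$ in the Grothendieck ring of stacks over $\C$.
\end{theorem}
\begin{proof}
Induce from $N$ a character that is non-trivial on the centre of $U$. This gives a faithful representation of dimension $p^2$, so we may take $n_0=4$.

Kriz \cite{Kr} proved that a semidirect product of an elementary abelian $p$-group by $C_p$ is good. This covers $M$ and $L$. So every type other than $U$ is good, and has $w_\infty=1$ by Lemma~\ref{Lgood}. Equation~(\ref{Estable}) becomes
$$2o_n(U)=p^n(w_\infty(U)-1)\qquad(n\geq4).$$
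This proves the first claim. Since $o_4(U)>0$ by \cite{KL}, we have $w_\infty(U)>1$. Lemma~\ref{LEk} then shows that $\{BU\}\neq1$.
\end{proof}

We have not evaluated the constant $o_4(U)$.

\section{The General Linear Case}\label{S6}
Let $G=GL_s(\F_p)$. Here $c_n(G)$ is the number of simultaneous similarity classes of commuting $n$-tuples of nilpotent matrices. We find a type that is not good by a construction familiar from the wildness of commuting pairs \cite{GP}.

\begin{lemma}\label{LGL}
If $s\geq63$, then $G$ has an abelian $p$-subgroup $A$, of order at least $p^{\lfloor(s-63)^2/4\rfloor}$, such that $U$ is a retract of $Z_G(A)$.
\end{lemma}
\begin{proof}
Let $R$ be the algebra of upper triangular $4\times4$ matrices over $\F_p$ with constant diagonal. It has dimension $7$, it is generated by $e_{12},e_{23},e_{34}$, and $R^\times=\F_p^\times\times U$. Let $W$ be the quotient of the graded $\F_p[x,y]$-module $\big(\F_p[x,y]/(x,y)^4\big)\otimes R$ by the submodule
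$$\{x^3\otimes v+x^2y\otimes ve_{12}+xy^2\otimes ve_{23}+y^3\otimes ve_{34}\ :\ v\in R\}.$$
Then $\dim W=70-7=63$.

A degree zero endomorphism of $W$ is induced by a linear map $\varphi\colon R\to R$ such that $1\otimes\varphi$ preserves this submodule. This says that $\varphi$ commutes with right multiplication by the three generators. So $\varphi$ is a left multiplication, and the degree zero endomorphisms of $W$ form the algebra $R$.

Put $W'=W\oplus\F_p^{s-63}$, where the second summand lies in degree zero and is killed by $x$ and $y$. Identify $G$ with $GL(W')$. As $W'$ is generated in degree zero, its endomorphism ring is non-negatively graded. A degree zero endomorphism preserves the second summand, since that is the space of degree zero vectors killed by $x$ and $y$. It therefore acts on the quotient $W$. We obtain homomorphisms
$$\mathrm{Aut}_{\F_p[x,y]}(W')\to R^\times\to U.$$
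The composite has a section, in which $U$ acts on $W$ by left multiplication and acts trivially on the second summand.

Let $B\subset GL_{s-63}(\F_p)$ be the group of block matrices $\left(\begin{smallmatrix}I&*\\0&I\end{smallmatrix}\right)$, with diagonal blocks of sizes as equal as possible. Let $A$ be generated by $1+x$, $1+y$ and $B$. It is an abelian $p$-group of the required order. Its centralizer lies in $\mathrm{Aut}_{\F_p[x,y]}(W')$ and contains the image of the section. So $U$ is a retract of $Z_G(A)$.
\end{proof}

\begin{theorem}
For odd $p$ and $s\geq63$, the group $G=GL_s(\F_p)$ is not good. More precisely, $o_n(G)\sim\kappa\,p^{jn}$, where $\kappa>0$ and
$$\lfloor(s-63)^2/4\rfloor\leq j<\lfloor s^2/4\rfloor.$$
\end{theorem}
\begin{proof}
Take $A$ as in Lemma~\ref{LGL}. Then $K^*(BU)$ is a summand of $K^*(BZ_G(A))$, so $o_n(Z_G(A))>0$ for all $n\geq2$ by \cite{KL}. Choosing $n_0\geq2$, we see from Lemma~\ref{Lgood} that $G$ is not good. Lemma~\ref{Lgrowth} gives the asymptotic formula, with $|A|\leq p^j<a$.

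An abelian $p$-subgroup of $G$ lies in $1+J$ for some commutative algebra $J$ of nilpotent matrices. By the theorem of Schur and Jacobson \cite{Ja}, a commutative subalgebra of $M_s(\F_p)$ has dimension at most $\lfloor s^2/4\rfloor+1$. Applying this to $\F_p\oplus J$ gives $a\leq p^{\lfloor s^2/4\rfloor}$.
\end{proof}

Both rows of Table~\ref{Tab1} are now established.

\begin{thebibliography}{99}
\bibitem{BS1} T.~Barthel and N.~Stapleton. Centralizers in good groups are good. \emph{Algebr. Geom. Topol.}, 16:1453--1472, 2016.
\bibitem{BS2} T.~Barthel and N.~Stapleton. Brown--Peterson cohomology from Morava $E$-theory. \emph{Compos. Math.}, 153:780--819, 2017.
\bibitem{Be} D.~Bergh. Functorial destackification of tame stacks with abelian stabilisers. \emph{Compos. Math.}, 153:1257--1315, 2017.
\bibitem{BGLL} D.~Bergh, S.~Gorchinskiy, M.~Larsen and V.~Lunts. Categorical measures for finite group actions. \emph{J. Algebraic Geom.}, 30:685--757, 2021.
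\bibitem{BLS} D.~Bergh, V.~Lunts and O.~Schn\"urer. Geometricity for derived categories of algebraic stacks. \emph{Selecta Math.}, 22:2535--2568, 2016.
\bibitem{Bi} F.~Bittner. The universal Euler characteristic for varieties of characteristic zero. \emph{Compos. Math.}, 140:1011--1032, 2004.
\bibitem{Ek1} T.~Ekedahl. The Grothendieck group of algebraic stacks. arXiv:0903.3143.
\bibitem{Ek2} T.~Ekedahl. A geometric invariant of a finite group. arXiv:0903.3148.
\bibitem{GP} I.~M.~Gelfand and V.~A.~Ponomarev. Remarks on the classification of a pair of commuting linear transformations in a finite-dimensional space. \emph{Funct. Anal. Appl.}, 3:325--326, 1969.
\bibitem{HKR} M.~J.~Hopkins, N.~J.~Kuhn and D.~C.~Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.}, 13:553--594, 2000.
\bibitem{HMS} S.~Hutchinson, S.~Marsh and N.~Strickland. Chromatic (co)homology of finite general linear groups. arXiv:1907.04970.
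\bibitem{Ja} N.~Jacobson. Schur's theorems on commutative matrices. \emph{Bull. Amer. Math. Soc.}, 50:431--436, 1944.
\bibitem{KSS} D.~Kaur, U.~B.~Sharma and A.~Singh. Branching rules and commuting probabilities for triangular and unitriangular matrices. \emph{J. Algebra Appl.}, 21, 2022.
\bibitem{Kr} I.~Kriz. Morava $K$-theory of classifying spaces: some calculations. \emph{Topology}, 36:1247--1273, 1997.
\bibitem{KL} I.~Kriz and K.~P.~Lee. Odd-degree elements in the Morava $K(n)$ cohomology of finite groups. \emph{Topology Appl.}, 103:229--241, 2000.
\bibitem{Ku} N.~J.~Kuhn. The Morava $K$-theories of some classifying spaces. \emph{Trans. Amer. Math. Soc.}, 304:193--205, 1987.
\bibitem{No} B.~Noohi. Homotopy types of topological stacks. \emph{Adv. Math.}, 230:2014--2047, 2012.
\bibitem{Ra} D.~C.~Ravenel. Morava $K$-theories and finite groups. \emph{Contemp. Math.}, 12:289--292, 1982.
\bibitem{RWY} D.~C.~Ravenel, W.~S.~Wilson and N.~Yagita. Brown--Peterson cohomology from Morava $K$-theory. \emph{$K$-Theory}, 15:147--199, 1998.
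\bibitem{Sh} U.~B.~Sharma. Simultaneous similarity classes of commuting matrices over a finite field. arXiv preprint, 2014.
\end{thebibliography}

\end{document}
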